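\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{hypothesis}[subsection]{Hypothesis}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\p}{\mathfrak p}
\newcommand{\fU}{\mathfrak U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
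\newcommand{\sH}{\mathscr H}
\newcommand{\sV}{\mathsf V}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\bas}{\mathrm{bas}}
\newcommand{\nb}{\mathrm{nb}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\DA}{\mathrm{DA}}
\newcommand{\RigDA}{\mathrm{RigDA}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Tate cycles on unitary Shimura varieties with arbitrary level at $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact Shimura variety for $G(U(1,n-1)\times U(n-1,1))$, attached to a real quadratic field in which $p$ is inert. When the level at $p$ is hyperspecial, Helm, Tian and Xiao proved that the supersingular locus accounts for the generic Tate classes in the middle cohomology. We remove the condition on the level. The automorphic representation may be arbitrarily ramified at $p$, and the Tate classes are realized by perfect complexes supported on the supersingular locus of any regular alteration. No genericity condition is needed when the component at $p$ is square-integrable. When it is supercuspidal, these classes span the whole isotypic component. We also treat other signatures and totally real fields of any degree.
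\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Langlands correspondence describes the Galois action on the cohomology of a Shimura variety, and it often exhibits Tate classes at a prime $p$ which do not exist globally. One would like to find the cycles modulo $p$ that explain them.

Tian and Xiao \cite{TX} found such cycles in the supersingular locus of quaternionic Shimura varieties. Helm, Tian and Xiao \cite{HTX} did so for a family of unitary Shimura varieties of every rank. Xiao and Zhu \cite{XZ} used the geometric Satake equivalence to extend these results to the basic locus of many Shimura varieties of Hodge type, and van den Hove \cite{vdH} has recently treated ramified groups at very special level. All of these theorems concern representations which are spherical at $p$ and have generic Satake parameters. At deeper level, van Hoften and Sempliner \cite{vHS} compare the cohomology of different Shimura varieties by means of the spectral action of Fargues and Scholze. Their comparison maps are constructed from $\ell$-adic sheaves rather than from cycles.

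In this paper we prove the theorem of \cite{HTX} with no condition on the level at $p$. Ramified representations can have many more Tate classes than generic spherical ones: the proportion of the cohomology that they fill rises from $1/n$ to as much as $1$.

\medskip
We now state the result. Let $F$ be a real quadratic field in which $p$ is inert, let $E_0$ be an imaginary quadratic field in which $p$ splits, and fix a place $\p$ of $E=E_0F$ above $p$. Let $G$ be the unitary similitude group of \cite{HTX}. It is attached to a division algebra of degree $n$ over $E$, has signatures $(1,n-1)$ and $(n-1,1)$, and satisfies $G(\Q_p)\simeq\Q_p^\times\times\GL_n(E_\p)$. Take a level $K=K^pK_p$, where $K^p$ is sufficiently small and $K_p$ is \emph{any} open subgroup of $K_p^0=\Z_p^\times\times\GL_n(\cO_{E_\p})$.

Let $X$ be the Shimura variety of level $K$ over $\Q_{p^2}$. It is projective of dimension $2r$, where $r=n-1$. Let $\cX$ be the normalization in $X$ of the smooth integral model of level $K^pK_p^0$. For a prime $\ell\neq p$, put
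\[
H=H^{2r}_\et\big(X_{\overline\Q_p},\overline\Q_\ell(r)\big).
\]
A \emph{Tate class} is an element of $H$ fixed by $\Gal(\overline\Q_p/L)$ for some finite extension $L$ of the base field. The Tate classes form a subspace $H^\fin$.

The scheme $\cX$ is in general singular, so we look for cycles on regular schemes above it. For a proper $\cO_L$-scheme $\cY$ with special fiber $Y_0$, we have the specialization map
\[
\mathrm{sp}\colon H^{2r}_\et\big(Y_{0,\overline{\mathbb F}_p},\overline\Q_\ell(r)\big)\longrightarrow H^{2r}_\et\big(\cY_{\overline\Q_p},\overline\Q_\ell(r)\big).
\]
In the present case the basic locus of $\cX$ is its supersingular locus.

\begin{definition}\label{D:comes}
A Tate class $t$ \emph{comes from the basic locus} if the following holds for every $L$ such that $\Gal(\overline\Q_p/L)$ fixes $t$, every regular flat projective $\cO_L$-scheme $\cY$, and every morphism $g\colon\cY\to\cX_{\cO_L}$. The class $g^*t$ is a $\overline\Q_\ell$-linear combination of classes $\mathrm{sp}(\ch_r(P))$, where $P$ is a perfect complex on $Y_0$ which is acyclic outside the preimage $Z$ of the basic locus.
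\end{definition}

By de Jong's theorem \cite{dJ}, we may take for $g$ an alteration such that the irreducible components of $Y_0$ are smooth. Then $g^*$ is injective, and $\ch_r(P)$ restricts on each component to the class of an algebraic cycle supported on $Z$. If $K_p=K_p^0$, we may take $\cY=\cX_{\cO_L}$. The supersingular locus then has pure dimension $r$, and a class that comes from it is a linear combination of its irreducible components.

Let $\pi$ be an irreducible admissible representation of $G(\A^\infty)$ whose isotypic component $H_\pi$ is nonzero, and let $\pi_\p$ be its component on $\GL_n(E_\p)$. Write the Langlands parameter of $\pi_\p$ as
\[
\phi=\bigoplus_{s=1}^u\tau_s\boxtimes\mathrm{Sp}_{m_s}.
\]
Here $\tau_s$ is an irreducible representation of the Weil group, and $\mathrm{Sp}_m$ is the irreducible representation of $\SL_2$ of dimension $m$. Let $\alpha_s$ be an eigenvalue of a Frobenius element on $\tau_s$. A power of Frobenius acts on $\tau_s$ by a scalar, so $\alpha_s$ is well defined up to a root of unity. If $\pi_\p$ is unramified, the $\alpha_s$ are its Satake parameters.

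\begin{theorem}\label{T:intro}
Assume that $\pi$ has a cuspidal base change, and that $\alpha_s/\alpha_{s'}$ is not a root of unity for $s\neq s'$. Then every Tate class in $H_\pi$ comes from the supersingular locus, and
\[
\dim H_\pi^\fin=\frac{\sum_s(\dim\tau_s)^2}{n^2}\,\dim H_\pi.
\]
\end{theorem}

The case $K_p=K_p^0$ is \cite[Theorem 1.1]{HTX}. At the other extreme, both assumptions hold automatically.

\begin{corollary}\label{C:intro}
If $\pi_\p$ is square-integrable, every Tate class in $H_\pi$ comes from the supersingular locus. If $\pi_\p$ is supercuspidal, every class in $H_\pi$ does.
\end{corollary}

Theorem~\ref{T:main} below is more precise. It allows a totally real field of any degree and any signatures $(a_i,n-a_i)$ with $n\mid\sum a_i$. It also gives a lower bound for the space of algebraic classes without any genericity condition. We do not prove the full Tate conjecture for $H_\pi$. When some $\alpha_s/\alpha_{s'}$ is a root of unity, the supersingular locus need not suffice (Remark~\ref{R:sharp}), and we do not construct the missing cycles.

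The proof does not describe the cycles by equations. Its main input is Scholze's motivic version \cite{Sc1,Sc2} of the theory of Fargues and Scholze \cite{FS}. The motive of the tube of the basic locus is obtained by applying Hecke operators on $\Bun_G$ to the automorphic forms on a definite inner form of $G$. The Weil group acts on each Hecke operator separately, and so produces many motivic classes from a single one. We correct these classes so that they are killed by the monodromy operator, after which they lift to the $K$-theory of $Y_0$. Their intersection matrix is given by the trace form of $\phi$.

The idea of computing such an intersection matrix through excursion operators is due to Xiao and Zhu \cite{XZ}, who build on V.~Lafforgue \cite{Laf}. The $\ell$-adic counterpart of our construction is close to \cite[Theorem 1]{vHS}. As in \cite{HTX}, we finish by counting dimensions.

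\medskip
Section~\ref{S:setup} states the general theorem and bounds the number of Tate classes. Section~\ref{S:motives} passes from motivic cohomology to cycles on special fibers. Section~\ref{S:Hecke} expresses the motive of the basic locus through Hecke operators. Section~\ref{S:cycles} constructs the classes and computes their intersection matrix.

\section{Tate classes on unitary Shimura varieties}\label{S:setup}

\subsection{Notation}
Put $k=\overline{\mathbb F}_p$ and $\Lambda=\overline\Q_\ell$, and let $C$ be the completion of $\overline\Q_p$. We fix isomorphisms $\overline\Q_p\simeq\mathbb C\simeq\Lambda$. Absolute values and positive square roots in $\Lambda$ are taken in $\mathbb C$.

From now on, $F$ is a totally real field of degree $f$ in which $p$ is inert, and $E_0$, $E$, $\p$ are as before. Let $q_1,\dots,q_f$ be the embeddings $E\to\overline\Q_p$ that induce $\p$. Using $q_1$, we regard the Weil group $W_\p$ of $E_\p$ as a normal subgroup of $W_{\Q_p}$ of index $f$.

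\subsection{Shimura varieties}
Fix a central division algebra of degree $n$ over $E$, split at $\p$, with a positive involution of the second kind. Let $G_a$ be an associated unitary similitude group with signature $(a_i,n-a_i)$ at $q_i$, as in \cite[\S2.2]{HTX}. We assume that
\[
a_1+\dots+a_f=mn\qquad\text{for an integer }m.
\]
Put $b=(0,\dots,0,n,\dots,n)$, with $m$ entries equal to $n$. By \cite[Lemma 2.9]{HTX}, there is a group $G_b$ of signature $b$ whose Hermitian space is isomorphic to that of $G_a$ over $\A^\infty$. We write $G(\A^\infty)$ for both groups of finite adelic points.

Let $K=K^pK_p$, where $K_p\subseteq K_p^0$ is open and $K^pK_p^0$ is neat, and let $\sH_K$ be its Hecke algebra over $\Lambda$. For $c\in\{a,b\}$, let $X_c$ be the PEL moduli space of level $K$ over $\Q_{p^f}$. It is a union of $\#\ker^1(\Q,G_c)$ copies of the canonical model, and this number does not depend on $c$ \cite[\S2.3]{HTX}. The scheme $X_b$ is finite. The variety $X=X_a$ is smooth and projective of dimension $\sum a_i(n-a_i)$. This number is congruent to $mn(n-1)$ modulo $2$, and we write it as $2r$.

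We define $\cX$, $H$ and $H^\fin$ as in the introduction, and we keep Definition~\ref{D:comes}. The basic locus is the closed subset of the special fiber where the $\p$-divisible group of the universal abelian variety is isoclinic.

\begin{hypothesis}\label{H:pi}
The representation $\pi$ of $G(\A^\infty)$ satisfies $H_\pi\neq0$. It is the finite part of an automorphic representation of $G_a(\A)$, cohomological for the trivial coefficients, whose base change $(\Pi,\psi)$ to $\GL_n(\A_E)\times\A_{E_0}^\times$ is cuspidal.
\end{hypothesis}

This is \cite[Hypothesis 2.5]{HTX} for our level $K$. The base change exists and is compatible with the local components at primes split in $E_0$; see \cite{Shin} and the proof of \cite[Lemma 4.17]{HTX}. In particular $\Pi_\p=\pi_\p$. Since $\Pi$ is an isobaric sum of discrete representations, it is automatically cuspidal if $\pi_\p$ is square-integrable. Under the hypothesis, $\Pi$ is tempered at all finite places \cite[Theorem 1.2]{Car}.

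\subsection{Two spaces of invariants}
Let $\phi\colon W_\p\times\SL_2(\Lambda)\to\GL_n(\Lambda)$ be the Langlands parameter of $\pi_\p$. Let $Q\subseteq\GL_n$ be the centralizer of $\phi(W_\p\times\{\pm1\})$; it is a product of general linear groups. Consider the representation
\[
\sV={\det}^{-m}\otimes\bigotimes_{i=1}^f\wedge^{a_i}(\Lambda^n)
\]
of $\GL_n$. Let $\sV^\fin$ be the space of vectors fixed by $\phi(W'\times\SL_2)$ for some open subgroup $W'\subseteq W_\p$ of finite index. A sufficiently small $W'$ acts by scalars on each $\tau_s$, and then $\phi(W'\times\SL_2)\subseteq Q$. Hence $\sV^Q\subseteq\sV^\fin$. The dimensions of these two spaces do not change when $\phi$ is replaced by its dual.

\begin{theorem}\label{T:main}
Let $\pi$ satisfy Hypothesis~\ref{H:pi}, and put $\mu=\dim H^0(X_{b,C},\Lambda)_\pi$.
\begin{enumerate}
\item We have $\dim H_\pi=\mu\dim\sV$ and $\dim H^\fin_\pi\leq\mu\dim\sV^\fin$.
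\item There is a subspace of $H_\pi^\fin$ of dimension $\mu\dim\sV^Q$ all of whose elements come from the basic locus.
\end{enumerate}
In particular, if $\sV^Q=\sV^\fin$, then every Tate class in $H_\pi$ comes from the basic locus.
\end{theorem}

We prove (1) at the end of this section and (2) in Section~\ref{S:cycles}.

\begin{example}
(1) Let $f=2$ and $a=(1,n-1)$, so that $\sV=\End(\Lambda^n)$. By the double commutant theorem, $\sV^Q$ is the algebra spanned by $\phi(W_\p\times\{\pm1\})$. It has one factor $\End(\tau_s)$ for each distinct pair $(\tau_s,\,m_s\bmod2)$. The space $\sV^\fin$ is the sum of the spaces $\Hom(\tau_s,\tau_{s'})$ for which $m_s=m_{s'}$ and $\alpha_s/\alpha_{s'}$ is a root of unity. So $\sV^Q=\sV^\fin$ if and only if, for all $s\neq s'$,
\begin{itemize}
\item $\alpha_s/\alpha_{s'}$ is not a root of unity when $m_s=m_{s'}$, and
\item $\tau_s\not\simeq\tau_{s'}$ when $m_s\equiv m_{s'}\pmod2$.
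\end{itemize}
The common dimension is then $\sum_s(\dim\tau_s)^2$. These conditions follow from the assumption of Theorem~\ref{T:intro}. Thus Theorem~\ref{T:main} implies Theorem~\ref{T:intro} and Corollary~\ref{C:intro}.

(2) Let $a$ be arbitrary and $\pi_\p$ be supercuspidal. Then $Q$ consists of scalars and $\sV^Q=\sV$. Every class in $H_\pi$ therefore comes from the basic locus.

(3) More generally, suppose that all $m_s$ equal $1$ and that $\alpha_2/\alpha_1,\dots,\alpha_u/\alpha_1$ are multiplicatively independent. Then $Q=\mathbb G_m^u$. A weight $(\lambda_s)$ of $Q$ on $\sV$ satisfies $\sum\lambda_s=0$, so $\prod\alpha_s^{\lambda_s}$ is a root of unity only for the zero weight. Hence $\sV^Q=\sV^\fin$ for every $a$.
\end{example}

\begin{remark}\label{R:sharp}
The basic locus does not account for all non-generic Tate classes. Take $a=(1,n-1)$ and $K_p=K_p^0$. By \cite[Theorem 2.6]{HTX}, Frobenius has a single eigenvalue $\zeta$ on $H^0(X_{b,C},\Lambda)_\pi$, which is a root of unity, and its eigenvalues on $H_\pi$ are the numbers $\zeta\alpha_s/\alpha_{s'}$. The supersingular components give a Galois-equivariant map from $n$ copies of the first space to the second \cite[\S4.16]{HTX}. So whenever some $\alpha_s/\alpha_{s'}$ is a root of unity other than $1$, there is a Tate class outside their span.
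\end{remark}

\subsection{Proof of Theorem~\ref{T:main}(1)}
Let $\rho$ be the semisimple $\ell$-adic representation of $\Gal(\overline E/E)$ attached to $\Pi$, normalized as in \cite[Remark 2.7]{HTX}. Let $E'\subset\mathbb C$ be the Galois closure of $E$, and let $\rho_i$ be the representation of $\Gal(\overline\Q/E')$ obtained from $\rho$ through $q_i$. The variety $X$ is defined over $E'$, so this Galois group acts on $H_\pi$.

Kottwitz \cite[Theorem 1]{Ko1} computes the traces of Frobenius on the $\pi$-part of the cohomology of $X_c$ at almost all places, in terms of a multiplicity $m_c(\pi)$; see also \cite[Theorem 2.6]{HTX}. By temperedness and purity, this $\pi$-part lies in the middle degree. We apply his formula at the places of $E'$ of degree one and use the Chebotarev density theorem. Up to a twist by a character of finite order, we obtain
\begin{equation}\label{E:Galois}
H_\pi^{\mathrm{ss}}\simeq\Big(\bigotimes_{i=1}^f\wedge^{a_i}\rho_i\Big)\big(\tfrac{mn(n-1)}2\big)^{\oplus\mu_a},
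\qquad \mu_c:=\#\ker^1(\Q,G_c)\cdot m_c(\pi)\cdot\dim\pi^K.
\end{equation}
Here the right side is semisimple by Chevalley's theorem. For $c=b$, the same formula gives $\mu=\mu_b$.

We have $m_a(\pi)=m_b(\pi)$. This is the comparison of trace formulas used in \cite[\S2.3]{XZ}, and we recall the argument. By \cite[\S\S3--4]{Ko1}, every $\varphi\in\sH_K$ satisfies
\[
\sum_{\pi'}m_c(\pi')\tr\pi'(\varphi)=\tau(G_c)\sum_\gamma \frac{e(I_\gamma)}{\mathrm{vol}(\R_{>0}\backslash I_\gamma(\R))}\,SO_\gamma(\varphi).
\]
Here $\tau$ is the Tamagawa number and $SO_\gamma$ is the stable orbital integral. The sum runs over the stable conjugacy classes in $G_c(\Q)$ that are elliptic over $\R$. The group $I_\gamma$ is the inner form of the real centralizer which is compact modulo the center, and $e(I_\gamma)$ is its Kottwitz sign. Inner forms have the same Tamagawa number. An $\R$-elliptic maximal torus of either group transfers to the other at every place, hence globally \cite[\S14]{Ko2}. So the right side does not depend on $c$, and linear independence of characters gives the equality. Therefore $\mu_a=\mu$ and $\dim H_\pi=\mu\dim\sV$.

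Now restrict \eqref{E:Galois} to a small open subgroup of $\Gal(\overline\Q_p/\Q_p)$. By \cite[Theorem 1.1]{Car}, the Frobenius-semisimple Weil--Deligne representation of $\rho$ at $\p$ is that of $\phi^\vee$, twisted by $\frac{1-n}2$. On our subgroup it is a sum of unramified twists of the $\mathrm{Sp}_{m_s}$, so it is unchanged by conjugation. Since every $q_i$ induces $\p$, all the $\rho_i$ give this same representation. The character $\det\phi$ has finite order, because the coefficients are trivial. It follows that the right side of \eqref{E:Galois} corresponds to $\mu$ copies of $\sV\circ\phi^\vee$.

As $\phi$ is tempered, a vector killed by monodromy and fixed by a power of Frobenius is fixed by $\SL_2$. Neither semisimplification nor Frobenius semisimplification decreases the dimension of the space of invariants. Hence $\dim H_\pi^\fin\leq\mu\dim\sV^\fin$. \qed

\section{Preliminaries on motives and special fibers}\label{S:motives}

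\subsection{Berkovich motives}\label{SS:Berk}
For a small v-stack $S$ over $k$, let $\D(S)$ be Scholze's category of motivic sheaves \cite{Sc1}, \cite[\S2]{Sc2}, with coefficients extended from $\Z[1/p]$ to the discrete field $\Lambda$. We write $\D(k)$ and $\D(C)$ for $S=\Spd k$ and $S=\Spd C$. These categories have six functors, and quasi-compact separated morphisms of finite cohomological dimension are proper for them. For $q\colon Y\to\Spd C$, put
\[
h(Y)=q_*\one,\qquad h_!(Y)=q_!\one.
\]
We use the following results from \cite[Propositions 1.5 and 1.13, Theorems 1.12 and 1.14]{Sc1}.
\begin{enumerate}
\item[(M1)] The category $\D(k)$ is the category $\DA(k)$ of \'etale motives over $k$ with coefficients in $\Lambda$.
\item[(M2)] The category $\D(C)$ is invariant under tilting. It is equivalent to the tensor category of pairs $(M,N)$, where $M\in\D(k)$ and $N\colon M\to M(-1)$ is locally nilpotent. Its compact objects are its dualizable objects.
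\item[(M3)] Modulo powers of $\ell$, the integral theory is that of overconvergent \'etale sheaves.
\end{enumerate}
Let $\Psi\colon\D(C)\to\D(k)$ be the functor that forgets $N$. By (M2), a morphism in $\D(k)$ which commutes with $N$ up to homotopy lifts to $\D(C)$. Also, $\Psi$ identifies the rings $\End(\one)=\Lambda$ of the two categories. By (M3), $\ell$-adic completion defines a $\Lambda$-linear realization functor on the compact objects of $\D(C)$. It sends $h(X_C)$ to $R\Gamma_\et(X_C,\Lambda)$.

To reach special fibers, we use Ayoub's category $\RigDA$ of \'etale rigid analytic motives, as developed in \cite{AGV}. We write $H^*_\mot$ for the motivic cohomology of schemes and rigid spaces defined by $\DA$ and $\RigDA$. The proof of the next lemma adapts an idea of Vezzani \cite{Vez}.

\begin{lemma}\label{L:compare}
For a smooth, quasi-compact and separated rigid space $Y$ over $C$, there are natural isomorphisms
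\[
H^i_\mot(Y,\Lambda(s))\simeq\Hom_{\D(C)}\big(\one,h(Y)(s)[i]\big),
\]
compatible with the maps to $\ell$-adic cohomology.
\end{lemma}

\begin{proof}
Berkovich motivic cohomology is multiplicative and satisfies \'etale hyperdescent, invariance under the ball, and the projective bundle formula. Restricting it to smooth rigid spaces therefore gives a map from left to right. This map is defined over $\Z[1/p]$, and modulo powers of $\ell$ it is the identity of \'etale cohomology.

By properness, $h$ satisfies the K\"unneth formula on the spaces in question. The compact objects of $\RigDA(C)$ are dualizable. So $h$ defines an exact tensor functor $\Phi$ from these objects to $\D(C)$, which sends the dual of the motive of $Y$ to $h(Y)$ and induces our map. We must show that $\Phi$ is bijective on morphisms out of $\one$.

There are two tensor functors on $\DA(k)$. The first is $\xi\colon\DA(k)\to\RigDA(C)$. It identifies $\DA(k)$ with the motives of smooth formal schemes $\fU$ over $W(k)$, and sends the motive of $\fU_k$ to that of the generic fiber $\fU_C$ \cite[\S3.1]{AGV}. The second is the pullback $\xi^\flat\colon\D(k)\to\D(C)$. We claim that $\Phi\xi\simeq\xi^\flat$ on compact objects.

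For $\fU=\Spf R$, put $\fU'=\Spf W((R/p)_{\mathrm{perf}})$. The space $\fU'_C$ is perfectoid, and its tilt is obtained from $(R/p)_{\mathrm{perf}}$ by base change to $C^\flat$. So $h(\fU'_C)$ is the image under $\xi^\flat$ of the dual of the motive of $\fU_k$. Let $\Delta\subset\fU'_C\times\fU_C$ be the open subspace defined by
\[
\big|[\bar x]\otimes1-1\otimes x\big|<1\qquad\text{for all }x\in R.
\]
Locally on $\fU$, a choice of \'etale coordinates identifies $\Delta$ with an open unit polydisc over $\fU'_C$. Hence $h(\Delta)=h(\fU'_C)$. The other projection now gives a map $h(\fU_C)\to h(\fU'_C)$, functorial in $\fU$ and compatible with products. It defines a morphism of tensor functors $\Phi\xi\to\xi^\flat$. Such a morphism is invertible on dualizable objects, which proves the claim.

The image of $\xi$ generates $\RigDA(C)$, and for $M\in\DA(k)$ one has
\[
\Hom(\one,\xi M)=\Hom(\one,M)\oplus\Hom(\one,M(-1)[-1])\cup\{p\},
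\]
where $\{p\}\in H^1_\mot(C,\Lambda(1))$ is the class of $p$; see \cite[\S\S3.7--3.8]{AGV} and \cite[\S4]{BGV}. By (M2), the same formula holds for $\xi^\flat$. Indeed, $\Hom_{\D(C)}(\one,\one(1)[1])=|C^\times|\otimes\Lambda$ is the line spanned by $\{p\}$ \cite[Proposition 1.6]{Sc1}. The functor $\Phi$ respects these decompositions, and the lemma follows.
\end{proof}

\subsection{Classes supported on the basic tube}
Let $X^\nb$ be the quasi-compact rigid subspace of $X$ that specializes outside the basic locus. Let $X^\bas$ be the complement of $X^\nb_C$ in the Berkovich space of $X_C$. It is open, and there is an exact triangle
\[
h_!(X^\bas)\longrightarrow h(X_C)\longrightarrow h(X_C^\nb).
\]
We define $\Alg\subseteq H$ to be the image of $\Hom\big(\one,h_!(X^\bas)(r)[2r]\big)$.

\begin{proposition}\label{P:alg}
Every element of $\Alg$ is a Tate class that comes from the basic locus.
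\end{proposition}

\begin{proof}
Let $t\in\Alg$. By Lemma~\ref{L:compare}, $t$ is the realization of a class $z\in H^{2r}_\mot(X_C,\Lambda(r))$ that vanishes on $X^\nb_C$. Here and below, generic fibers are regarded as rigid spaces. By continuity \cite[\S2.8]{AGV}, the class $z$ and its vanishing descend to a finite extension $L'$ of $\Q_{p^f}$. So $t$ is a Tate class.

Let $L$, $\cY$, $g$ and $Z$ be as in Definition~\ref{D:comes}. We may assume that $L'$ is a Galois extension of $L$. Averaging $z$ over $\Gal(L'/L)$ does not change $t$. By \'etale descent, we may therefore assume that $z$ is defined over $L$ and vanishes on $X_L^\nb$.

Let $i$ and $j$ be the inclusions of the special and generic fibers of the scheme $\cY$. The comparison of algebraic and rigid nearby cycles \cite[\S3.8]{AGV} says that, for an open subset $U\subseteq Y_0$, the motivic cohomology of the tube of $U$ is $H^*(U,i^*j_*\Lambda(r))$, functorially in $U$. Thus $g^*z$ is a class in $H^{2r}(Y_0,i^*j_*\Lambda(r))$ which vanishes on $Y_0\setminus Z$. It lifts to cohomology with supports in $Z$.

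The localization triangle $i^!\Lambda\to\Lambda\to i^*j_*\Lambda$ gives an exact sequence
\[
H^{2r}_{\mot,Z}(Y_0,\Lambda(r))\longrightarrow H^{2r}_Z(Y_0,i^*j_*\Lambda(r))\longrightarrow H^{2r+1}_{\mot,Z}(\cY,\Lambda(r)).
\]
The Chern character identifies rational homotopy $K$-theory $KH_e$ with $\bigoplus_sH^{2s-e}_\mot(-,\Q(s))$, with or without supports; see \cite{Cis} and \cite[\S\S14.2, 16.2]{CD}. So the last group is a summand of $KH_{-1}(\cY\text{ on }Z)\otimes\Lambda$. As $\cY$ is regular, this is a negative $K$-group of coherent sheaves on $Z$, and it is zero. Hence $g^*z$ comes from the first group.

The first group is the image of $KH_0(Y_0\text{ on }Z)\otimes\Lambda$ under $\ch_r$. On schemes of characteristic $p$, the map $K\to KH$ is an equivalence after inverting $p$ \cite[Theorem 9.6]{TT}. So this group is spanned by the classes $\ch_r(P)$, where $P$ is perfect on $Y_0$ and acyclic outside $Z$. Finally, the map $\Lambda\to i^*j_*\Lambda$ is defined integrally, and modulo powers of $\ell$ it induces the specialization map. Thus $g^*t$ is a linear combination of the classes $\mathrm{sp}(\ch_r(P))$.
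\end{proof}

\section{The basic locus and Hecke operators}\label{S:Hecke}

\subsection{Notation}
In the rest of the paper, $G$ denotes the group $\mathbb G_m\times\mathrm{Res}_{E_\p/\Q_p}\GL_n$ over $\Q_p$. Its dual group is $\widehat G=\mathbb G_m\times\GL_n^f$. The minuscule representation of $\widehat G$ attached to the signature $c\in\{a,b\}$ is
\[
V_c=\chi\otimes\bigotimes_{i=1}^f\wedge^{c_i}S_i.
\]
Here $\chi$ is a character of $\mathbb G_m$ that does not depend on $c$. According to sign conventions, the $S_i$ are either the standard representations of the factors $\GL_n$ or their duals. The group $W_{\Q_p}$ permutes them transitively, with stabilizer $W_\p$. A change of conventions replaces $\phi$ by $\phi^\vee$ below, which does not affect Theorem~\ref{T:main}.

Let $\Bun_G$ be the stack over $k$ of $G$-bundles on the Fargues--Fontaine curve. Let $j_1$ be the inclusion of the trivial stratum. The basic classes of the two Shimura data coincide, since they have the same Kottwitz invariant. Let
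\[
j\colon[*/J]\longrightarrow\Bun_G
\]
be the corresponding open stratum. We have $J\simeq G(\Q_p)$, because the cocharacter attached to $b$ is central. We formally adjoin a square root of $\one(1)$ to our categories. The original categories embed fully faithfully in the enlarged ones.

The following theorem collects the results that we need from \cite{FS} and \cite{Sc2}. The symbol $\star$ denotes horizontal composition of natural transformations, and $|\cdot|$ is the norm character of $W_{\Q_p}$.

\begin{theorem}[Fargues--Scholze, Scholze]\label{T:FS}
\leavevmode
\begin{enumerate}
\item The objects of $\D([*/J])$ are the smooth representations of $J$ in $\D(k)$, and likewise for the trivial stratum. If $\sigma$ is admissible, then $j_!\sigma$ is suave (universally locally acyclic).
\item There is a $\Lambda$-linear monoidal functor $V\mapsto T_V$ from $\Rep(\widehat G)$ to the $\D(k)$-linear endofunctors of $\D(\Bun_G)$. There are maps $N\colon T_V\to T_V(-1)$, functorial in $V$ and satisfying the Leibniz rule. Under \textup{(M2)}, the pair $(T_V,N)$ is the Hecke operator
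\[
\D(\Bun_G)\longrightarrow\D(\Bun_G\times\Spd C).
\]
If $V$ is irreducible and minuscule, with flag variety of dimension $d$, this operator is pullback and pushforward along the Hecke correspondence, followed by $(d/2)[d]$.
\item Each $w\in W_{\Q_p}$ gives isomorphisms $[w]\colon T_V\to T_{{}^wV}$. They are multiplicative in $w$ and satisfy $[w]N=|w|\,N[w]$.
\item Let $x$ be $N$ or $[w]$, acting on $T_V$. The isomorphisms $T_VT_U\simeq T_UT_V$ induced by $V\otimes U\simeq U\otimes V$ carry $x\star\id$ to $\id\star x$.
\item For $w\in W_\p$, the excursion operator
\[
\id\longrightarrow T_{S_1}T_{S_1^\vee}\xrightarrow{\ [w]\star\id\ }T_{S_1}T_{S_1^\vee}\longrightarrow\id
\]
acts on $j_!\pi_p$ by the scalar $\tr\phi^{\mathrm{ss}}(w)$, where $\phi^{\mathrm{ss}}(w)=\phi\big(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2})\big)$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 3.1]{Sc2}. Parts (2)--(4) are the cases of one and two legs of the construction in \cite[\S\S4--6]{Sc2}. There, a Hecke operator with a finite set $I$ of legs is given an action of $I$ copies of the Weil--Deligne group, compatibly with tensor products and with fusion. The resulting excursion operators agree with the $\ell$-adic ones, which is how \cite[Theorems 1.1 and 1.2]{Sc2} are proved. Part (5) then follows from \cite[Theorems I.9.6 and IX.7.2]{FS}, which identify the parameters for our group with the usual ones.

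\subsection{Uniformization}
Fix a basic $p$-divisible group $\mathbb X$ with PEL structure over $k$. Consider abelian varieties $A$ over $k$, up to quasi-isogeny, with our endomorphism, polarization and $K^p$-level structures, together with a quasi-isogeny $A[p^\infty]\to\mathbb X$ respecting the structures. Their isomorphism classes form a profinite set $\Xi$ with an action of $J$. This definition does not involve the signature.

Let $\mathcal M_c$ be the Rapoport--Zink space of signature $c$ and infinite level over $C$. The uniformization theorem \cite[Theorems 6.30 and 6.36]{RZ} gives Hecke-equivariant isomorphisms
\begin{equation}\label{E:RZ}
X_c^\bas\simeq(\Xi\times\mathcal M_c/K_p)/J\qquad(c=a,b),
\end{equation}
where $X_a^\bas=X^\bas$ and $X_b^\bas=X_{b,C}$. Since $p$ splits in $E_0$, the local moduli problem reduces to one of EL type, and $p=2$ is allowed.

The space $\mathcal M_b$ is a torsor under both $J$ and $G(\Q_p)$. Choosing a point of it identifies
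\[
\cA:=C^\infty(\Xi,\Lambda)\quad\text{with}\quad\varinjlim_{K_p}H^0(X_{b,C},\Lambda).
\]
So $\cA$ is admissible, and it is semisimple under $J$ and the prime-to-$p$ Hecke algebra. Its $\pi$-isotypic summand $\cA_\pi$ is a finite sum of copies of $\pi_p$.

For $\cF\in\D(\Bun_G)$ and $V\in\Rep(\widehat G)$, put
\[
M_V(\cF)=\big((j_1^*T_V\cF)^{K_p},N\big)\in\D(C).
\]
The algebra $\sH_K$ acts on $M_V(j_!\cA)$ and $M_V(j_*\cA)$. Its prime-to-$p$ part acts through $\cA$, and its part at $p$ acts on the $K_p$-invariants.

\begin{proposition}\label{P:unif}
There are $\sH_K$-equivariant isomorphisms
\[
M_{V_a}(j_!\cA)\simeq h_!(X^\bas)(r)[2r],\qquad M_{V_a}(j_*\cA)\simeq h(X^\bas)(r)[2r],
\]
under which $j_!\cA\to j_*\cA$ induces the map that forgets supports. Similarly,
\[
M_{V_b}(j_!\cA)\xrightarrow{\ \sim\ }M_{V_b}(j_*\cA)\simeq H^0(X_{b,C},\Lambda)\otimes\one.
\]
\end{proposition}

\begin{proof}
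Let $\mathrm{Fl}_c$ be the flag variety of signature $c$ over $C$, of dimension $d$. Modifying the trivial bundle gives a cohomologically smooth map
\[
\beta\colon[\mathrm{Fl}_c/K_p]\longrightarrow\Bun_G\times\Spd C
\]
\cite[\S2]{Sc2}. By Theorem~\ref{T:FS}(2) and proper base change, $M_{V_c}(\cF)$ is the pushforward of $\beta^*\cF_C(d/2)[d]$ to $\Spd C$. Here the two kinds of pushforward agree, since $\mathrm{Fl}_c$ is proper and $\Lambda$ has characteristic zero.

Let $\gamma\colon[\Xi/J]\to[*/J]$ be the projection, so that $\cA=\gamma_*\one=\gamma_!\one$. By \cite[Corollary 24.3.5]{SW}, $\mathcal M_c$ classifies the modifications of type $c$ between the trivial bundle and the bundle of $\mathbb X$. So \eqref{E:RZ} says that $X_c^\bas$ is the fiber product of $[\Xi/J]$ and $[\mathrm{Fl}_c/K_p]$ over $\Bun_G$. The assertions for $j_!\cA=(j\gamma)_!\one$ follow by base change.

The object $j_*\cA$ is the Verdier dual of the suave object $j_!\cA^\vee$, so its formation commutes with base change to $\Spd C$. It commutes with $\beta^*$ by smooth base change. This gives the assertions for $j_*\cA$. All these base change maps are compatible with $j_!\to j_*$ and with the Hecke action.
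\end{proof}

\section{Construction of the cycles and their intersection matrix}\label{S:cycles}

\subsection{A tensor category}\label{SS:tensor}
Consider the formal twists $V(s)$ with $V\in\Rep(\widehat G)$ and $s\in\Z$, and put $T_{V(s)}=T_V(s)$. Call a homotopy class of $\D(k)$-linear transformations $x\colon T_V\to T_{V'}$ between two such functors \emph{central} if, for all $U$, the commutativity isomorphisms carry $x\star\id_{T_U}$ to $\id_{T_U}\star x$.

Central transformations are closed under linear combinations and composition. They are closed under $\star$ by the hexagon identity. They include the morphisms of $\Rep(\widehat G)$, and they include $N$ and $[w]$ by Theorem~\ref{T:FS}(4). So the objects $V(s)$, with the central transformations as morphisms, form a rigid symmetric monoidal $\Lambda$-linear category $\cC_0$.

The commutative ring $\End_{\cC_0}(\one)$ acts on $j_!\pi_p$. It does so through a character, by Schur's lemma and the full faithfulness of $j_!$. It acts on $j_*\pi_p$ through the same character, since $j_*$ is fully faithful and the map $j_!\pi_p\to j_*\pi_p$ is nonzero. Let $\cC$ be obtained from $\cC_0$ by extending scalars along this character on all spaces of morphisms. It is a rigid symmetric monoidal category with $\End_\cC(\one)=\Lambda$. Theorem~\ref{T:FS}(5) says that the categorical trace in $\cC$ satisfies
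\begin{equation}\label{E:trace}
\tr\big([w]\mid S_1\big)=\tr\phi^{\mathrm{ss}}(w)\qquad(w\in W_\p).
\end{equation}

Let $\cF$ be $j_!\cA_\pi$ or $j_*\cA_\pi$. By centrality, an element $z\in\End_{\cC_0}(\one)$ acts on $T_V\cF$ as $T_V(z_\cF)$, hence through our character. Therefore $V\mapsto\Psi M_V(\cF)$ is a functor from $\cC$ to the homotopy category of $\D(k)$. These two functors commute with $\sH_K$, and $j_!\cA_\pi\to j_*\cA_\pi$ gives a natural transformation between them.

Call a morphism of $\cC$ \emph{horizontal} if it commutes with $N$. Horizontal morphisms include those of $\Rep(\widehat G)$, and they are closed under composition and tensor product. The morphism $[w]$ need not be horizontal, and the next lemma corrects it. Let $\overline B\subseteq\End(\Lambda^n)$ be the semisimple algebra spanned by $\phi(W_\p\times\{\pm1\})$.

\begin{lemma}\label{L:horizontal}
\leavevmode
\begin{enumerate}
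\item There are horizontal isomorphisms $S_1\simeq S_i$ in $\cC$ for all $i$.
\item There is a subalgebra $B\subseteq\End_\cC(S_1)$ of horizontal morphisms with a surjective homomorphism $B\to\overline B$ that preserves traces.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\subseteq\End_\cC(S_1)$ be the span of the $[w]$ with $w\in W_\p$, and let $\overline R\subseteq\End(\Lambda^n)$ be the span of the $\phi^{\mathrm{ss}}(w)$. The algebra $\overline R$ is semisimple, so its trace form is nondegenerate. By \eqref{E:trace}, every linear relation among the $[w]$ therefore holds among the $\phi^{\mathrm{ss}}(w)$. We obtain a surjection $R\to\overline R$ that preserves traces.

An element $x$ of its kernel satisfies $\tr(x^i)=0$ for all $i\geq1$. We claim that $x^n=0$. This is the Cayley--Hamilton argument of \cite[\S7]{Laf}. The antisymmetrizer $\sum_\sigma\mathrm{sgn}(\sigma)\sigma$ is zero on $S_1^{\otimes(n+1)}$. Compose it with $x^{\otimes n}\otimes\id$ and take the partial trace over the first $n$ factors. Each of the $n!$ cycles of length $n+1$ contributes $(-1)^nx^n$. Every other permutation contributes a multiple of some $\tr(x^i)$ with $i\geq1$. The claim follows.

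Let $w_0\in W_\p$ be a Frobenius element. By the claim, $[w_0]$ is killed by a power of the characteristic polynomial of $\phi^{\mathrm{ss}}(w_0)$. So it has spectral idempotents in $R$. As $\phi$ is tempered, its eigenvalues have absolute values $|w_0|^{\kappa/2}$ with $\kappa\in\Z$. Let $\epsilon_\kappa\in R$ be the sum of the spectral idempotents with a given $\kappa$. Its image in $\overline R$ is the projector onto the subspace of weight $\kappa$ for $\SL_2$.

For every polynomial $P$, Theorem~\ref{T:FS}(3) gives $P([w_0])\,N=N\,P(|w_0|\,[w_0])$. Hence $\epsilon_{\kappa+2}N=N\epsilon_\kappa$. For any $w\in W_{\Q_p}$, define an isomorphism
\[
\theta(w)=[w]\circ\sum_\kappa|w|^{-\kappa/2}\epsilon_\kappa\colon\ S_1\longrightarrow{}^wS_1.
\]
It is horizontal, because
\[
\theta(w)N=[w]\,N\sum_\kappa|w|^{-(\kappa+2)/2}\epsilon_\kappa=N\,[w]\sum_\kappa|w|^{-\kappa/2}\epsilon_\kappa=N\theta(w).
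\]
This proves (1). If $w\in W_\p$, then $\theta(w)$ lies in $R$ and has image $\phi(w,1)$. The element $\sum_\kappa(-1)^\kappa\epsilon_\kappa$ is also horizontal, and it has image $\phi(1,-1)$. The algebra $B$ generated by these elements satisfies (2).
\end{proof}

\begin{proposition}\label{P:matrix}
Put $e=\dim\sV^Q$. There are horizontal morphisms
\[
x_1,\dots,x_e\colon V_b\longrightarrow V_a,\qquad y_1,\dots,y_e\colon V_a\longrightarrow V_b
\]
in $\cC$ such that $y_ix_{i'}=\delta_{ii'}\,\id$.
\end{proposition}

\begin{proof}
We may omit the common factor $\chi$. By Lemma~\ref{L:horizontal}(1), we may replace each $S_i$ by $S_1$. Put $\nu=mn$. Then $V_a$ and $V_b$ become the summands of $S_1^{\otimes\nu}$ cut out by idempotents $\pr_a,\pr_b\in\Q[\mathfrak S_\nu]$, which are products of antisymmetrizers. The second summand is $(\wedge^nS_1)^{\otimes m}$. It is invertible of dimension one, so each of its endomorphisms is a scalar, equal to its trace.

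The algebra $B_\nu=B^{\otimes\nu}\rtimes\mathfrak S_\nu$ acts on $S_1^{\otimes\nu}$ by horizontal morphisms. It also acts on $(\Lambda^n)^{\otimes\nu}$ through $B\to\overline B$. The two actions have the same traces. Indeed, in any rigid symmetric monoidal category, the trace of $(z_1\otimes\dots\otimes z_\nu)\sigma$ is the product, over the cycles of $\sigma$, of the traces of the corresponding products of the $z_i$.

The image of $B_\nu$ in $\End((\Lambda^n)^{\otimes\nu})$ is the commutant of $Q$. To see this, let $\overline B'$ be the commutant of $\overline B$, so that $Q$ is its group of units. The image of $B_\nu$ is a quotient of the semisimple algebra $\overline B^{\otimes\nu}\rtimes\mathfrak S_\nu$. Its commutant is the space of symmetric tensors in $(\overline B')^{\otimes\nu}$, which is spanned by the $g^{\otimes\nu}$ with $g\in Q$. The double commutant theorem gives the assertion.

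Since $Q$ is reductive, composition is a perfect pairing between the $e$-dimensional spaces
\[
\Hom_Q\Big({\det}^m,\bigotimes_i\wedge^{a_i}(\Lambda^n)\Big)\quad\text{and}\quad\Hom_Q\Big(\bigotimes_i\wedge^{a_i}(\Lambda^n),{\det}^m\Big).
\]
Choose dual bases, and lift them to elements $x_i\in\pr_aB_\nu\pr_b$ and $y_i\in\pr_bB_\nu\pr_a$. The element $y_ix_{i'}$ has trace $\delta_{ii'}$ on $(\Lambda^n)^{\otimes\nu}$, hence also in $\cC$. It is therefore the scalar $\delta_{ii'}$ on $V_b$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}(2)}
Let $v_1,\dots,v_\mu$ be a basis of $H^0(X_{b,C},\Lambda)_\pi$, and let $v_1^*,\dots,v^*_\mu$ be the dual basis. By Proposition~\ref{P:unif}, both $M_{V_b}(j_!\cA_\pi)$ and $M_{V_b}(j_*\cA_\pi)$ are equal to $H^0(X_{b,C},\Lambda)_\pi\otimes\one$, with $N=0$. Applying the two functors of Subsection~\ref{SS:tensor}, we obtain morphisms in $\D(k)$
\[
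x_i\circ v_l\colon\one\longrightarrow\Psi M_{V_a}(j_!\cA_\pi),\qquad
v_l^*\circ y_i\colon\Psi M_{V_a}(j_*\cA_\pi)\longrightarrow\one.
\]
They commute with $N$, so they lift to $\D(C)$. Since $\cA_\pi$ is a direct summand of $\cA$, Proposition~\ref{P:unif} turns the lifts into morphisms
\[
z_{i,l}\colon\one\longrightarrow h_!(X^\bas)(r)[2r],\qquad
\lambda_{i,l}\colon h(X^\bas)(r)[2r]\longrightarrow\one.
\]

The $\sH_K$-modules $H$ and $H^0(X_{b,C},\Lambda)$ are semisimple and finite-dimensional. So some $\varphi\in\sH_K$ acts on both as the projector onto the $\pi$-isotypic component. Replace $z_{i,l}$ by $\varphi\circ z_{i,l}$. This does not change $\Psi(z_{i,l})$, because $x_i$ commutes with $\varphi$ and $\varphi v_l=v_l$. The image $t_{i,l}$ of $z_{i,l}$ in $H$ now lies in $\Alg\cap H_\pi$.

Consider the composite
\[
\one\xrightarrow{\ z_{i',l'}\ }h_!(X^\bas)(r)[2r]\longrightarrow h(X_C)(r)[2r]\longrightarrow h(X^\bas)(r)[2r]\xrightarrow{\ \lambda_{i,l}\ }\one.
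\]
It is a scalar, which we may compute after applying $\Psi$. The two middle arrows compose to the map induced by $j_!\cA\to j_*\cA$. By naturality and Proposition~\ref{P:matrix}, the scalar is
\[
v_l^*\big(y_ix_{i'}v_{l'}\big)=\delta_{ii'}\delta_{ll'}.
\]

The objects $\one$ and $h(X_C)$ are compact, so we can apply the $\ell$-adic realization to the resulting maps $\one\to h(X_C)(r)[2r]\to\one$. We get linear forms on $H$ that are dual to the classes $t_{i,l}$. These $\mu e$ classes are therefore linearly independent. By Proposition~\ref{P:alg}, every element of their span is a Tate class that comes from the basic locus. \qed

\begin{remark}
For $a=(1,n-1)$, the pairing used above is the trace form on $\overline B$. If $\pi_\p$ is unramified and $\gamma=\phi(w_0)$, then $\overline B$ is spanned by $1,\gamma,\dots,\gamma^{n-1}$, and
\[
\det\big(\tr\gamma^{i-i'}\big)_{0\leq i,i'<n}=\pm\frac{\prod_{s<s'}(\alpha_s-\alpha_{s'})^2}{(\alpha_1\cdots\alpha_n)^{n-1}}.
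\]
Up to a power of $p$, this is the determinant obtained in \cite[\S6]{HTX} by intersecting the supersingular components directly.
\end{remark}

\end{document}
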